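\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hit}{\operatorname{Hit}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\numberwithin{equation}{section}

\begin{document}

\title[Differential operators on harmonic polynomials]
{Differential operators on harmonic and diagonal harmonic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

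\subjclass[2020]{05E05, 13A50, 17B66, 55S10}
\keywords{Harmonic polynomials, Steenrod operators, Schubert polynomials,
Hilbert scheme, Jet differentials}

\begin{abstract}
We study the deformed Steenrod operators
$P_k=\sum_i x_i^k(1+qx_i\partial_i)$. On Schur polynomials, $P_1$ is the
transpose of Nenashev's operator $\xi+q\nabla$. Using the Leibniz rule, we
realize the sum of the images of the $P_k$ as the space of boundaries in a
deformed Koszul complex.

For one set of $n\geq2$ variables, we prove the conjectures of Wood and of
Hivert and Thi\'ery in a sharp form. The quotient by these images is the graded
regular representation of $S_n$ if and only if $q$ is not of the form $-a/b$
with $1\leq a\leq n\leq b$. We also find all $q$ for which Schubert polynomials
form a basis of the quotient. As an application, we decompose the space of
Demailly's invariant jet differentials of unbounded order.

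For two sets of variables, we prove the conjecture of Bergeron, Borie and
Thi\'ery for $S_n$: for generic $q$, the quotient is isomorphic to the space of
diagonal harmonics, of dimension $(n+1)^{n-1}$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A polynomial in $x_1,\dots,x_n$ is harmonic if it is killed by all the operators
$\sum_i\partial_i^k$, where $\partial_i=\partial/\partial x_i$ and $k\geq1$. By a
theorem of C.\,Chevalley~\cite{Che}, harmonic polynomials form the regular
representation of $S_n$. They are dual to the cohomology of the flag variety,
which has a basis of Schubert polynomials. In his work on the hit problem for the
Steenrod algebra, R.\,Wood~\cite{W1,W2} replaced the power sums by certain first
order differential operators, and he conjectured that the regular representation
appears again. F.\,Hivert and N.\,Thi\'ery~\cite{HT} joined the two settings in a
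family with a parameter $q$ and extended the conjecture to it.
F.\,Bergeron, N.\,Borie and N.\,Thi\'ery~\cite{BBT} extended it further, to
several sets of variables.

In this paper we prove the conjectures for one set of variables, and we determine
all exceptional values of $q$. For two sets of variables we prove the conjecture
for generic $q$.

A similar problem is treated in the paper of G.\,Nenashev~\cite{Nen}. It studies two
operators $\xi$ and $\nabla$ which remove a box from a Young diagram, the second
one with the content of the box as a weight. Both obey the Leibniz rule, and a
shift of indices takes $\nabla+\mu\xi$ to $\nabla+(\mu+1)\xi$. The results
of~\cite{Nen} on Schur functions rest on a key lemma, which describes the joint
kernel of the two operators. The Steenrod operators carry this pencil over from
symmetric polynomials to all polynomials. In our proof, the Leibniz
rule lets us give the operators polynomial coefficients, and this produces a
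complex. A similar shift, which is multiplication by variables, reduces this complex
to fewer variables and proves our key lemma.

\subsection{Operations on polynomials}
Let $R=\bC[x_1,\dots,x_n]$ and $E_i=x_i\partial_i$. For $q\in\bC$ and $k\geq1$, put
$$P_k=\sum_{i=1}^n x_i^k(1+qE_i),\qquad
\Hit_q=\sum_{k\geq1}P_kR,\qquad \Q_q=R/\Hit_q.$$
The elements of $\Hit_q$ are called hit polynomials. The quotient $\Q_q$ is a
graded $S_n$-module. For $q=0$ it is the coinvariant algebra, and $q=1$ is the
case considered by Wood. The graded dual of $\Q_q$ is the space of $q$-harmonics,
i.e., the joint kernel of the operators
$\sum_i(qx_i\partial_i^{k+1}+\partial_i^k)$. We have $[P_1,P_k]=q(k-1)P_{k+1}$, so
for $q\neq0$ the first two operators suffice. On Schur polynomials,
$$P_1s_\lambda=\sum_{\lambda'=\lambda+(i,j)}\bigl(1+q(j-i)\bigr)s_{\lambda'},$$
which is the transpose of $\xi+q\nabla$.

\begin{example}
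For $n=2$ we have $P_1(1)=x_1+x_2$, and in degree two
$$P_1(x_1)=(1+q)x_1^2+x_1x_2,\qquad P_1(x_2)=x_1x_2+(1+q)x_2^2,\qquad
P_2(1)=x_1^2+x_2^2.$$
The determinant of these three quadratic forms is $2(1+q)$. Thus all quadratic
forms are hit unless $q=-1$.
\end{example}

We need two sets of exceptional values. Here $a$ and $b$ are integers, not
necessarily coprime:
$$B_n=\{-a/b:\ 1\leq a\leq n,\ a\leq b\},\qquad
B_n^*=\{-a/b:\ 1\leq a\leq n\leq b\}\subseteq B_n.$$

\begin{problem}
Show that $\Q_q\cong\Q_0$ as graded $S_n$-modules for $q=1$ (Wood), and more
generally for every $q$ which is not of the form $-a/b$ with $1\leq a\leq n$ and
$b\geq1$ (Hivert and Thi\'ery). Find the exact set of exceptional values.
\end{problem}

Partial results were obtained in~\cite{HT}, by F.\,Bergeron, A.\,Garsia and
N.\,Wallach~\cite{BGW}, and by M.\,D'Adderio and L.\,Moci~\cite{DM}. In
particular, the values in $B_n^*$ are known to be exceptional and were conjectured
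to be the only ones, see~\cite{DM}. In a different language, B.\,Feigin and
D.\,Fuchs~\cite{FF} studied tensor products of modules of tensor densities on the
line. They showed that such a product is generated by $n!$ monomials under a
nonresonance condition, see also~\cite{FKK}. This gives the bound
$\dim\Q_q\leq n!$ for nonresonant parameters. As far as we know, the opposite
bound was open for general $n$.

It is useful to give each variable its own parameter.

\begin{definition}
For $\mu=(\mu_1,\dots,\mu_n)\in\bC^n$, put
$$L_kf=\sum_{i=1}^n(E_i+\mu_i)(x_i^kf),\qquad J_\mu=\sum_{k\geq1}L_kR.$$
We call $\mu$ \emph{nonresonant} if $\sum_{i\in S}\mu_i+m\neq0$ for every nonempty
$S\subseteq\{1,\dots,n\}$ and every integer $m\geq|S|$. A vector
$c\in\bZ_{\geq0}^n$, and also the monomial $x^c$, is called \emph{staircase} if
$c_i\leq n-i$ for all $i$.
\end{definition}

Our key lemma is the following.

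\begin{lemma}\label{key}
If $\mu$ is nonresonant, then the $n!$ staircase monomials form a basis of
$R/J_\mu$.
\end{lemma}

It leads to a complete solution of the problem.

\begin{theorem}\label{main1}
Let $n\geq2$ and $q\in\bC$.
\begin{enumerate}
\item If $q\notin B_n^*$, then $\Q_q\cong\Q_0$ as graded $S_n$-modules. If
$q\in B_n^*$, then $\dim\Q_q>n!$.
\item The Schubert polynomials $\mathfrak S_w$, $w\in S_n$, form a basis of $\Q_q$
if and only if $q\notin B_n$.
\end{enumerate}
\end{theorem}

\subsection{Diagonal harmonics}\label{diagintro}
Let $A=\bC[t_1,\dots,t_\ell]$, and let $\mm\subset A$ be the ideal of polynomials
without constant term. Replace each variable $x_i$ by an $\ell$-tuple $X_i$, so
that $R=A^{\otimes n}$, and let $E_i$ be the Euler operator of $X_i$. For $g\in A$
we write $g_i=g(X_i)$. Following~\cite{BBT}, put
$$P_g=\sum_{i=1}^ng_i(1+qE_i),\qquad \Hit_q=\sum_{g\in\mm}P_gR,\qquad
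\Q_q^{(\ell)}=R/\Hit_q.$$
This quotient is a $\bZ^\ell$-graded $S_n$-module. For $q=0$ it is the algebra of
diagonal coinvariants, which is dual to the space of diagonal harmonics.
M.\,Haiman~\cite{H2} proved that $\dim\Q_0^{(2)}=(n+1)^{n-1}$.

\begin{problem}[Bergeron, Borie and Thi\'ery]\label{bbt}
Show that $\Q_q^{(\ell)}\cong\Q_0^{(\ell)}$ for generic $q$.
\end{problem}

We solve this problem for $\ell=2$.

\begin{theorem}\label{main2}
For each $n$ there is a finite set $Z_n$ of algebraic numbers such that
$\Q_q^{(2)}\cong\Q_0^{(2)}$ as bigraded $S_n$-modules for all
$q\notin B_n\cup Z_n$. In particular, $\dim\Q_q^{(2)}=(n+1)^{n-1}$ when $q$ is
transcendental, and when $q$ is positive and sufficiently small.
\end{theorem}

The transcendental case is equivalent to the statement for a formal parameter $q$.

\subsection*{The structure of the paper}
In \S2 we collect the known facts that we use. In \S3 we construct the complex for
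any number of sets of variables.

In \S4.1 we reduce the complex to fewer variables, and in \S4.2 we prove the key
lemma. In \S4.3 and \S4.4 we treat the values of $q$ in $B_n^*$ and in
$B_n\setminus B_n^*$, which completes the proof of Theorem~\ref{main1}.

In \S5 we return to several sets of variables and prove Theorem~\ref{main2}. The
last section~\S6 contains applications to wreath products and to jet
differentials.

\section{Coinvariants and the Hilbert scheme}

A subscript $m$ on a graded space denotes its component of degree $m$. We write
$\operatorname{ch}$ for the graded character, with $z$ marking the degree.

\begin{theorem}[cf.~\cite{Che,Mac,St}]\label{classical}
Let $\ell=1$. The ring $R$ is free over the ring of symmetric polynomials, so
$$\operatorname{ch}\Q_0=\operatorname{ch}R\cdot\prod_{k=1}^n(1-z^k).$$
The Schubert polynomials $\mathfrak S_w$, $w\in S_n$, form a basis of the span of
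the staircase monomials, and they form a basis of $\Q_0$. The
$S_{n-1}$-invariants of $\Q_0$ have the basis $1,x_1,\dots,x_1^{n-1}$, where
$S_{n-1}$ permutes $x_2,\dots,x_n$. The multiplicity in $(\Q_0)_m$ of the
irreducible module indexed by $\lambda$ is the number of standard Young tableaux
of shape $\lambda$ with major index $m$.
\end{theorem}

Now let $A=\bC[t_1,t_2]$, and let $\Hilb^N$ be the Hilbert scheme of ideals
$I\subset A$ of colength $N$. The isospectral Hilbert scheme $Y_N$ is the reduced
scheme of tuples $(I,X_1,\dots,X_N)$ such that $X_1,\dots,X_N\in\bC^2$ are the
points of $I$, listed with multiplicities. It is finite over $\Hilb^N$. Let
$\mathcal B$ be the tautological bundle on $Y_N$, with fibers $A/I$.

\begin{theorem}[cf.~\cite{Bri,H1,H2}]\label{haiman}
\leavevmode
\begin{enumerate}
\item The scheme $Y_N$ is irreducible and Cohen--Macaulay of dimension $2N$. The
points $X_1,\dots,X_N$ are distinct on a dense open subset.
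\item The locus $X_1=\dots=X_N$ in $Y_N$ has dimension $N+1$.
\item For all $j\geq0$ and $i>0$ we have $H^i(Y_N,\mathcal B^{\otimes j})=0$. The
natural map
$\bC[X_1,\dots,X_N]\otimes A^{\otimes j}\to H^0(Y_N,\mathcal B^{\otimes j})$ is
surjective, and it is an isomorphism for $j=0$.
\end{enumerate}
\end{theorem}

Part (2) follows from the theorem of J.\,Brian\c con that the punctual Hilbert
scheme has dimension $N-1$. Part (3) is \cite[Theorem~2.1]{H2}, written on $Y_N$
instead of $\Hilb^N$.

\section{Hit polynomials as boundaries}

In this section $\ell$ is arbitrary, and we use the notation of
\S\ref{diagintro}. For $\mu\in\bC^n$ and $g\in A$, put
$L_gf=\sum_i(E_i+\mu_i)(g_if)$ and $J_\mu=\sum_{g\in\mm}L_gR$. A scalar $\mu$
stands for the vector $(\mu,\dots,\mu)$. The degree of a homogeneous $g$ is
denoted by $|g|$.

\begin{proposition}\label{conj}
Let $q\neq0$ and $\mu=1/q\notin\bZ_{\leq0}$. Then $\prod_i(E_i+\mu)$ is an
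$S_n$-equivariant automorphism of $R$ which rescales monomials and maps $\Hit_q$
onto $J_\mu$.
\end{proposition}

\begin{proof}
Call this operator $U$. Its eigenvalues are nonzero. Let $g$ be homogeneous, and
let $f$ be a monomial of degree $c_i$ in $X_i$. Both $UP_gf$ and $qL_gUf$ are equal
to
$$q\,\prod_j(c_j+\mu)\cdot\sum_i(c_i+|g|+\mu)\,g_if.\qedhere$$
\end{proof}

\subsection{Differential operators $d_\mu$ and $\nabla_g$}
Let $\Omega$ be the exterior algebra over $R$ with generators
$\theta_1,\dots,\theta_n$, and let $\iota_i$ be the odd derivation
$\partial/\partial\theta_i$. The $E_i$ act on coefficients, and $S_n$ permutes both
the $X_i$ and the $\theta_i$. The word ``degree'' always refers to the degree of
the coefficients. Define
$$d_\mu=\sum_i(E_i+\mu_i)\iota_i,\qquad \omega_g=\sum_ig_i\theta_i\quad(g\in A).$$
The operators $E_i+\mu_i$ commute with each other and with all $\iota_j$. Hence
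$d_\mu^2=0$.

\begin{definition}
Let $C\subset\Omega$ be the $R$-subalgebra generated by the $\omega_g$ with
$g\in\mm$. Let $\widetilde C$ be the $R$-subalgebra generated by the $\omega_g$ with
$g\in A$. We write $C^j$ for the part of $C$ with exactly $j$ factors $\theta$.
\end{definition}

The operator $d_\mu$ is not a derivation. However, its commutator with $\omega_g$
is a derivation up to a multiplication operator.

\begin{proposition}\label{leibniz}
For a homogeneous $g\in A$, the operator
$\nabla_g=\sum_ig_i(E_i-|g|\,\theta_i\iota_i)$ satisfies the Leibniz rule on
$\Omega$, and
\begin{equation}\label{cartan}
d_\mu(\omega_g\eta)+\omega_g\,d_\mu\eta
=\nabla_g\eta+\sum_i(\mu_i+|g|)g_i\,\eta\qquad(\eta\in\Omega).
\end{equation}
Furthermore, $C$ and $\widetilde C$ are stable under $d_\mu$, and
$H_0(C,d_\mu)=R/J_\mu$.
\end{proposition}

\begin{proof}
Both $E_i$ and $\theta_i\iota_i$ are even derivations, so $\nabla_g$ is one. We have
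$\iota_i(\omega_g\eta)=g_i\eta-\omega_g\iota_i\eta$, and
\begin{align*}
(E_i+\mu_i)(g_i\eta)&=g_i(E_i+\mu_i+|g|)\eta,\\
(E_i+\mu_i)(\omega_g\iota_i\eta)&=|g|\,g_i\theta_i\iota_i\eta
+\omega_g(E_i+\mu_i)\iota_i\eta.
\end{align*}
Summing over $i$ gives~\eqref{cartan}.

The derivation $\nabla_g$ preserves $R$, and
$\nabla_g\omega_h=(|h|-|g|)\omega_{gh}$ for homogeneous $h$. By the Leibniz rule,
it preserves $C$ and $\widetilde C$. Every element of $C^j$ with $j\geq1$ is a sum
of elements $\omega_g\eta$ with $\eta\in C^{j-1}$ and $g\in\mm$ homogeneous. So
\eqref{cartan} shows that $d_\mu C^j\subset C^{j-1}$, by induction on $j$. The same
argument applies to $\widetilde C$. Finally, $d_\mu(f\omega_g)=L_gf$.
\end{proof}

\begin{remark}
For $\ell=1$, the complex $(C,d_\mu)$ is a Lie--Rinehart homology complex in the
sense of~\cite{Rin}, or equivalently a twisted logarithmic de Rham complex.
Contracting such complexes along an Euler field, as we do in \S4.1, is a standard
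device, see e.g.~\cite{CNM}.
\end{remark}

The next proposition gives elements of $J_\mu$ with simple leading terms. For a set
$S$ of indices, let $X_S$ be the list of the $X_i$ with $i\in S$, and let
$E_S=\sum_{i\in S}E_i$.

\begin{proposition}\label{elementary}
Let $\mu$ be a scalar, $1\leq k\leq n$ and $s\geq1$. Let
$G\in A_s^{\otimes k}$ be $S_k$-invariant. Then, for every $f\in R$,
$$\sum_{|S|=k}(k\mu+E_S)\bigl(G(X_S)f\bigr)\in J_\mu.$$
\end{proposition}

\begin{proof}
The expression equals $d_\mu(f\eta)$, where
$\eta=\sum_{|S|=k}G(X_S)\sum_{i\in S}\theta_i$. It remains to show that
$\eta\in C^1$. Symmetric tensors are spanned by tensor powers, so we can assume
that $G=g^{\otimes k}$. Then the coefficient of $\theta_i$ in $\eta$ is
$$g_i\,e_{k-1}(g_j:\ j\neq i)=\sum_{r=1}^k(-1)^{r-1}e_{k-r}(g_1,\dots,g_n)\,g_i^r,$$
where $e_r$ is the elementary symmetric polynomial. Hence
$\eta=\sum_{r=1}^k(-1)^{r-1}e_{k-r}(g_1,\dots,g_n)\,\omega_{g^r}$.
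\end{proof}

\section{New point of view on $q$-harmonics}

In this section $\ell=1$. We write $\omega_k=\sum_ix_i^k\theta_i$ for $k\geq0$,
$e_k=e_k(x_1,\dots,x_n)$ and $x_S=\prod_{i\in S}x_i$. Let $1_S$ be the indicator
vector of $S$. Multiplication by variables shifts the parameters:
\begin{equation}\label{shift}
d_\mu(x_S\eta)=x_S\,d_{\mu+1_S}\eta.
\end{equation}

\subsection{From $n$ to $n-1$ variables}
Each $x_i$ is a root of $\prod_j(x_j-t)$. Hence
\begin{equation}\label{ch}
\sum_{k=0}^n(-1)^ke_{n-k}\,\omega_{k+s}=0\qquad(s\geq0).
\end{equation}
It follows that $\omega_1,\dots,\omega_n$ generate $C$. Since
$\det(x_i^k)_{i,k=1}^n\neq0$, the algebra $C$ is the exterior algebra over $R$ on
these generators.

Let $C_{(i)}$ be the analogous algebra in the variables $x_j$, $j\neq i$, and put
$$\mu^{(i)}=(\mu_1+1,\dots,\mu_{i-1}+1,\mu_{i+1},\dots,\mu_n).$$

\begin{proposition}\label{filtration}
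Let $n\geq1$. The complex $(C,d_\mu)$ has subcomplexes
$C=F_0\supset F_1\supset\dots\supset F_n$ with the following properties.
\begin{enumerate}
\item Multiplication by $x_1\cdots x_{i-1}$ induces an isomorphism of complexes
$(C_{(i)},d_{\mu^{(i)}})\cong F_{i-1}/F_i$.
\item If $\mu_1+\dots+\mu_n+m\neq0$ for all integers $m\geq n$, then $F_n$ is
exact.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\kappa=e_n\omega_0$. By~\eqref{ch},
$\kappa=\sum_{k=1}^n(-1)^{k-1}e_{n-k}\omega_k$. Thus $\kappa\in C$, and we can use
$\kappa$ as a generator in place of $\omega_n$. So $C=C'\oplus\kappa C'$, where $C'$
is the exterior algebra over $R$ on $\omega_1,\dots,\omega_{n-1}$. Since
$\widetilde C=C+\omega_0C$, we get
$$e_n\widetilde C=e_nC+\kappa C=e_nC'\oplus\kappa C'.$$
Define
$$F_i=x_1\cdots x_i\,C+e_n\widetilde C=x_1\cdots x_i\,C'\oplus\kappa C'.$$
These are subcomplexes by~\eqref{shift} and Proposition~\ref{leibniz}. We have
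$F_0=C$ and $F_n=e_n\widetilde C$.

(1) Let $r_i\colon C\to C_{(i)}$ be the substitution $x_i=0$, $\theta_i=0$. It kills
$\kappa$, and it identifies $C'/x_iC'$ with $C_{(i)}$. So it is surjective, with
kernel $x_iC'\oplus\kappa C'$. For $\eta\in C$ we have $\iota_i\eta\in x_i\Omega$,
because this holds for the generators $\omega_k$, $k\geq1$. Therefore $r_i$ kills
the $i$-th term of the differential, and it is a map of complexes
$(C,d_{\mu'})\to(C_{(i)},d_{\mu^{(i)}})$, where $\mu'=\mu+1_{\{1,\dots,i-1\}}$.

By~\eqref{shift}, multiplication by $x_1\cdots x_{i-1}$ is a map of complexes
$(C,d_{\mu'})\to F_{i-1}/F_i$. It is also surjective, with the same kernel
$x_iC'\oplus\kappa C'$. This proves (1).

(2) The subcomplex $F_n=e_n\widetilde C$ is stable under multiplication by
$\omega_0$. For $g=1$, formula~\eqref{cartan} reads
$$d_\mu\omega_0+\omega_0d_\mu=\sum_i(E_i+\mu_i).$$
In degree $m$ the right hand side is the scalar $\mu_1+\dots+\mu_n+m$. All nonzero
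components of $F_n$ have degree $m\geq n$, so this scalar is nonzero. Hence every
cycle of $F_n$ is a boundary.
\end{proof}

\subsection{Proof of the key lemma}
The key lemma is the second statement of the next proposition.

\begin{proposition}\label{acyclic}
If $\mu$ is nonresonant, then $H_j(C,d_\mu)=0$ for $j>0$, and the staircase
monomials form a basis of $H_0(C,d_\mu)=R/J_\mu$.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Each $\mu^{(i)}$ is again
nonresonant. By Proposition~\ref{filtration} and the induction hypothesis, $F_n$ is
exact and each $F_{i-1}/F_i$ has only zeroth homology. The long exact sequences
show that $C$ has only zeroth homology. They also show that a basis of $H_0$ is
formed by the products of $x_1\cdots x_{i-1}$ with the staircase monomials in
$x_1,\dots,\widehat{x_i},\dots,x_n$, for $i=1,\dots,n$.

Every staircase vector $c$ has a zero entry, since $c_n=0$. The map
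\begin{equation}\label{delete}
c\mapsto(c_1-1,\dots,c_{i-1}-1,c_{i+1},\dots,c_n)
\end{equation}
is a bijection from the staircase vectors whose first zero is in position $i$ to
all staircase vectors of length $n-1$. So our basis consists exactly of the
staircase monomials.
\end{proof}

\begin{corollary}\label{generic}
If $q\notin B_n$, then the staircase monomials form a basis of $\Q_q$, and
$\Q_q\cong\Q_0$ as graded $S_n$-modules.
\end{corollary}

\begin{proof}
For $q=0$ this is Theorem~\ref{classical}. Otherwise $\mu=1/q$ is nonresonant and
does not lie in $\bZ_{\leq0}$. By Proposition~\ref{conj}, we can replace $\Q_q$ by
$R/J_\mu$, and the first statement is the key lemma.

The differential $d_\mu$ preserves degrees and commutes with $S_n$. The generator
$\omega_k$ is invariant and has degree $k$. By Proposition~\ref{acyclic},
$$\operatorname{ch}(R/J_\mu)=\sum_j(-1)^j\operatorname{ch}C^j
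=\operatorname{ch}R\cdot\prod_{k=1}^n(1-z^k)=\operatorname{ch}\Q_0.\qedhere$$
\end{proof}

This already proves the conjectures of Wood and of Hivert and Thi\'ery.

\begin{corollary}\label{lower}
For all $q\in\bC$ and $m\geq0$, the $S_n$-module $(\Q_q)_m$ has a direct summand
isomorphic to $(\Q_0)_m$.
\end{corollary}

\begin{proof}
The module $(\Q_q)_m$ is the cokernel of the map
$(P_1,\dots,P_m)\colon\bigoplus_{k=1}^mR_{m-k}\to R_m$, which is equivariant and
polynomial in $q$. On each isotypic component, the rank of this map takes its
maximal value for all but finitely many $q$. By Corollary~\ref{generic}, this value
is the rank at $q=0$.
\end{proof}

\subsection{Exceptional values}
The first part of the next proposition is known, see~\cite{DM}. We include a short
proof.

\begin{proposition}\label{singular}
Let $n\geq2$. If $q\in B_n^*$, then $\dim\Q_q>n!$. If $q\in B_n$, then the staircase
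monomials do not span $\Q_q$.
\end{proposition}

\begin{proof}
Write $q=-a/b$ as in the definition of $B_n^*$ or $B_n$, and put $\mu=1/q$. We can
assume that $a\geq2$, since otherwise we can double $a$ and $b$.

Suppose first that $a\leq n\leq b$. For a set $S$ of size $a$ containing $1$, define
a functional $\varphi_S$ on $R_b$ as follows. Put $\varphi_S(x^c)=c_1+\mu$ if $x^c$
involves only variables from $S$, and $\varphi_S(x^c)=0$ otherwise. Let $x^c$ have
degree $b-k$. If $x^c$ involves a variable outside $S$, then clearly
$\varphi_S(P_kx^c)=0$. Otherwise,
$$\mu\,\varphi_S(P_kx^c)=\sum_{i\in S}(c_i+\mu)(c_1+\mu+k\delta_{i1})
=(c_1+\mu)(b+a\mu)=0.$$
Hence $\varphi=\sum_S\varphi_S$ is an $S_{n-1}$-invariant functional on $(\Q_q)_b$.
It is nonzero, because $\varphi(x_1^b)=\binom{n-1}{a-1}(b-b/a)$. But $(\Q_0)_b$ has
no nonzero $S_{n-1}$-invariants, as $b\geq n$. By Corollary~\ref{lower},
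$\dim\Q_q>n!$.

Now suppose only that $a\leq n$ and $a\leq b$. Setting $x_1=\dots=x_{n-a}=0$ maps
$\Q_q$ onto the analogous quotient in $a$ variables. The latter has dimension
greater than $a!$, because $q\in B_a^*$. This substitution takes each staircase
monomial to zero or to one of the $a!$ staircase monomials in $a$ variables. So the
staircase monomials do not span $\Q_q$.
\end{proof}

Part (2) of Theorem~\ref{main1} follows from Corollary~\ref{generic} and
Proposition~\ref{singular}.

\subsection{The remaining values}
Let $q=-a/b\in B_n\setminus B_n^*$, and put $\mu=1/q=-b/a$. Then
\begin{equation}\label{range}
-2<\mu<-1.
\end{equation}
Indeed, $b=a$ would give $q=-n/n\in B_n^*$. If $b\geq2a$, then
$j=\lfloor n/a\rfloor$ satisfies $ja\leq n\leq jb$, and again $q\in B_n^*$. The first
example of such a value is $q=-3/4$ for $n=5$.

For these $q$ the staircase monomials are not a basis, so we filter $R$ in another
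way.

\begin{lemma}\label{support}
Let $\mu>-2$ be a real number, and let $m\geq0$ satisfy $k\mu+m\neq0$ for
$k=1,\dots,n$. Then $\dim(R/J_\mu)_m\leq\dim(\Q_0)_m$.
\end{lemma}

\begin{proof}
Let $R^{\geq k}$ be the span of the monomials which involve at least $k$ variables.
It is stable under all the $L_j$. For a set $S$, let $R_S=\bC[x_i:\ i\in S]$, and let
$J_{\mu+1,S}\subset R_S$ be the space $J_{\mu+1}$ in these variables. We identify
$R^{\geq k}/R^{\geq k+1}$ with $\bigoplus_{|S|=k}R_S$ through multiplication by
$x_S$. Then $L_j$ acts on $R_S$ as the same operator with parameter $\mu+1$.
Therefore
$$W^k=(R^{\geq k}+J_\mu)/(R^{\geq k+1}+J_\mu)\quad\text{is a quotient of}\quad
V^k=\bigoplus_{|S|=k}R_S/J_{\mu+1,S},$$
with degrees shifted by $k$. The parameter $\mu+1>-1$ is nonresonant. By the key
lemma, each summand of $V^k$ has a staircase basis. In particular,
$\dim V^k=n!/(n-k)!$.

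For $k\geq1$, let $\rho\colon R\to V^k$ send $f$ to the family $(f|_S)$, where $f|_S$
is obtained by setting the variables outside $S$ to zero. Take $f\in R_{m-k}$. By
Proposition~\ref{elementary}, the polynomial $\sum_{|S|=k}(k\mu+E_S)(x_Sf)$ lies in
$J_\mu\cap R^{\geq k}$. Its image in $V^k$ is $(k\mu+m)\rho(f)$. Hence $W^k_m$ is a
quotient of $V^k_{m-k}/\rho(R_{m-k})$.

We now bound the rank of $\rho$ from below. Let $\Gamma(n,k)$ be the set of
$c\in\bZ_{\geq0}^n$ which have at least $n-k$ zeros and become staircase vectors of
length $k$ after deleting their first $n-k$ zeros. (These are the monomials of
Garsia and Procesi~\cite{GP} for a hook shape.) We claim that the elements
$\rho(x^c)$, $c\in\Gamma(n,k)$, are linearly independent.

For $n=k$ this is the key lemma. Let $n>k$, and suppose that a nontrivial
combination $f$ of these monomials lies in $\ker\rho$. Let $i$ be the smallest
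position of a zero among the exponent vectors occurring in $f$. Set $x_i=0$. The
surviving monomials are those whose first zero is in position $i$, and they give
distinct elements of $\Gamma(n-1,k)$. We obtain a nontrivial combination in the
kernel of the map $\rho$ for $n-1$ variables. This contradicts the induction
hypothesis, and the claim follows.

By~\eqref{delete}, there are $(k-1)!$ staircase vectors of length $k$ with the first
zero in a given position $i$. An element of $\Gamma(n,k)$ is obtained by inserting
$n-k$ zeros before this zero. Hence
$$|\Gamma(n,k)|=(k-1)!\sum_{i=1}^k\binom{n-k+i-1}{i-1}
=(k-1)!\binom n{k-1}=\frac{n!}{(n-k+1)!}.$$

Put $\Gamma(n,0)=\emptyset$, and write $\Gamma(n,k)_r$ for the set of vectors in
$\Gamma(n,k)$ with sum $r$. We have proved that
$$\dim(R/J_\mu)_m\leq u_m:=\sum_{k=0}^n
\bigl(\dim V^k_{m-k}-|\Gamma(n,k)_{m-k}|\bigr).$$
The numbers $u_m$ do not depend on $\mu$, and
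$$\sum_mu_m=\sum_{k=0}^n\frac{n!}{(n-k)!}-\sum_{k=1}^n\frac{n!}{(n-k+1)!}=n!.$$
For $\mu=1$ the inequality applies to every $m$. Together with
Proposition~\ref{conj} and Corollary~\ref{generic}, it gives $\dim(\Q_0)_m\leq u_m$.
Both sides sum to $n!$, so $u_m=\dim(\Q_0)_m$ for all $m$.
\end{proof}

In small degrees the condition on $m$ can be dropped.

\begin{lemma}\label{small}
Let $-2<\mu<-1$ and $q=1/\mu$. Then $(\Q_q)_m\cong(\Q_0)_m$ for all $m<n$.
\end{lemma}

\begin{proof}
We use induction on $n$. Call $m$ \emph{resonant} if $m=-k\mu$ for some integer
$k\geq1$. If $m$ is not resonant, the statement follows from
Proposition~\ref{conj}, Lemma~\ref{support} and Corollary~\ref{lower}, for any
number of variables.

Let $m<n$ be resonant. Then $m\geq2$ and $n\geq3$. Since $|\mu|>1$, the number $m-1$
is not resonant. Let $R'=\bC[x_1,\dots,x_{n-2}]$, and let $\Q'_q$ be the
corresponding quotient. Then
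\begin{equation}\label{prime}
\dim(\Q'_q)_r=\dim(\Q'_0)_r\qquad\text{for all }r\leq m-1.
\end{equation}
For $r=m-1$ this holds because $r$ is not resonant. For $r\leq m-2$ we have $r<n-2$,
and the induction hypothesis applies.

Let $\tau$ be the transposition of $x_{n-1}$ and $x_n$. We denote the
$(-1)$-eigenspace of $\tau$ by a superscript minus. We have $R^-=R'\otimes N$, where
$N$ is the space of antisymmetric polynomials in $x_{n-1},x_n$. Its Hilbert series
$h(z)$ is divisible by $z$. On $R'\otimes N$, the operator $P_k$ is the sum of the
same operator on $R'$ and an operator which raises the degree in $N$. Filtering by
the degree in $N$, we get
$$\dim(\Q_q^-)_m\leq\sum_{r=0}^{m-1}\dim(\Q'_q)_r\,\dim N_{m-r}.$$
By~\eqref{prime}, the right hand side is the coefficient of $z^m$ in
$$h(z)(1-z)^{2-n}\prod_{k=1}^{n-2}(1-z^k).$$
By Theorem~\ref{classical}, the Hilbert series of $\Q_0^-$ is this series multiplied
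by $(1-z^{n-1})(1-z^n)$. The two series agree in degrees less than $n$, because $z$
divides $h(z)$. Thus $\dim(\Q_q^-)_m\leq\dim(\Q_0^-)_m$.

By Corollary~\ref{lower}, $(\Q_q)_m\cong(\Q_0)_m\oplus M$ for some module $M$. We
have just shown that $M^-=0$. So $\tau$ acts trivially on $M$, and hence so does
$S_n$.

It remains to show that every symmetric polynomial of degree $m$ is hit. Let
$\lambda$ be a partition of $m$ with $l$ parts, so that $1\leq l<n$. The polynomial
$P_{\lambda_1}\cdots P_{\lambda_l}(1)$ is symmetric, and its monomials involve at
most $l$ variables. Exactly $l$ variables occur only if each operator introduces a
new variable. So this polynomial is a positive multiple of the monomial symmetric
polynomial indexed by $\lambda$, plus terms indexed by partitions with fewer parts.
By induction on $l$, all monomial symmetric polynomials of degree $m$ are hit.
Hence $M=0$.
\end{proof}

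\begin{proof}[Proof of Theorem~\ref{main1}]
Only the first statement of (1) for $q\in B_n\setminus B_n^*$ is left. In this case
$\mu=1/q$ satisfies~\eqref{range}. For $m\geq n$ and $1\leq k\leq n$ we have
$k\mu+m\neq0$, since $q\notin B_n^*$. So $(\Q_q)_m\cong(\Q_0)_m$ by
Proposition~\ref{conj}, Lemma~\ref{support} and Corollary~\ref{lower}. For $m<n$ we
use Lemma~\ref{small}.
\end{proof}

\section{Deformed operators for diagonal harmonics}

We return to an arbitrary number $\ell$ of sets of variables. First we bound the
degrees occurring in the quotient. The leading term argument is in the spirit of
Garsia and Stanton~\cite{GS}.

\begin{lemma}\label{bounded}
There is a number $D$, depending only on $\ell$ and $n$, such that $\Q_q^{(\ell)}$
vanishes in total degrees greater than $D$ for all $q\notin B_n$.
\end{lemma}

\begin{proof}
The algebra $\Q_0^{(\ell)}$ is finite dimensional, so we can assume that $q\neq0$.
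By Proposition~\ref{conj}, it suffices to consider $R/J_\mu$ with $\mu=1/q$.

The Segre product $\bigoplus_sA_s^{\otimes k}$ is a finitely generated algebra, so
it is a finite module over its $S_k$-invariants. Hence there is $s_0\geq1$ such
that, for every $1\leq k\leq n$, the space $A_{s_0}^{\otimes k}$ lies in the ideal
generated by the invariants of positive degree.

Let $M$ be a monomial of degree $c_i$ in $X_i$. Let
$\lambda_1\geq\dots\geq\lambda_n$ be the $c_i$ in decreasing order, and put
$\lambda_{n+1}=0$. Suppose that $\lambda_k-\lambda_{k+1}>s_0$ for some $k\leq n$, and
let $S$ be the set of positions of the $k$ largest $c_i$. Then $M$ is divisible by a
monomial of degree $s_0$ in each $X_i$, $i\in S$, which involves no other variables.
By the choice of $s_0$, the monomial $M$ is a linear combination of products
$G(X_S)f$. Here $G\in A_s^{\otimes k}$ is invariant, $1\leq s\leq s_0$, and $f$ is a
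monomial with degree vector $c'=c-s1_S$.

Apply Proposition~\ref{elementary} to $G$ and $f$. The term indexed by $S$ is
$$(k\mu+\lambda_1+\dots+\lambda_k)\,G(X_S)f,$$
and the scalar is nonzero because $q\notin B_n$. The term indexed by $S'\neq S$ has
degree vector $c'+s1_{S'}$. The entries of $c'$ in $S$ are strictly greater than its
other entries. So the sum of squares of the entries of $c'+s1_{S'}$ is less than
$\sum_ic_i^2$.

By induction on $\sum_ic_i^2$, the space $R/J_\mu$ is spanned by the monomials with
$\lambda_k-\lambda_{k+1}\leq s_0$ for all $k$. Their total degree is at most
$s_0\binom{n+1}2$.
\end{proof}

Let $\delta=\sum_i\iota_i$. This is an $R$-linear odd derivation with
$\delta\omega_g=\sum_ig_i$. So $(C,\delta)$ is a complex, and
$H_0(C,\delta)=\Q_0^{(\ell)}$. Problem~\ref{bbt} reduces to a statement about this
undeformed complex.

\begin{proposition}\label{criterion}
Suppose that $H_1(C,\delta)=0$. Then there is a finite set $Z$ of algebraic numbers
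such that $\Q_q^{(\ell)}\cong\Q_0^{(\ell)}$ as $\bZ^\ell$-graded $S_n$-modules for
all $q\notin B_n\cup Z$.
\end{proposition}

\begin{proof}
Put $\delta_q=\delta+q\sum_iE_i\iota_i$. Then $\delta_0=\delta$, and
$\delta_q=q\,d_{1/q}$ for $q\neq0$. By Proposition~\ref{leibniz}, $(C,\delta_q)$ is a
complex of $\bZ^\ell$-graded $S_n$-modules for every $q$. By
Proposition~\ref{conj}, we have $H_0(C,\delta_q)\cong\Q_q^{(\ell)}$ for
$q\notin B_n$.

Restrict the complex to one multidegree and one isotypic component. It becomes
finite dimensional, and $\delta_q$ is given by matrices with entries in $\bQ[q]$.
Let $r_j(q)$ be the rank of $\delta_q$ on $C^j$. Since $\delta_q^2=0$ and
$H_1(C,\delta)=0$, we have
$$r_1(q)+r_2(q)\leq\dim C^1=r_1(0)+r_2(0).$$
Outside a finite set of algebraic numbers, $r_1(q)\geq r_1(0)$ and
$r_2(q)\geq r_2(0)$. For such $q$ both inequalities are equalities. Thus this
component of $H_0$ has the same dimension at $q$ as at $0$. By Lemma~\ref{bounded},
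only finitely many components have to be considered.
\end{proof}

Theorem~\ref{main2} now follows from the next statement. Its proof is modeled on
Haiman's resolution of the zero fiber of the Hilbert scheme~\cite{H2}. We add one
more point, which plays the role of the origin.

\begin{theorem}
For $\ell=2$, we have $H_j(C,\delta)=0$ for all $j>0$.
\end{theorem}

\begin{proof}
Put $N=n+1$ and $Y=Y_N$. Evaluation at $X_i$ is a map of bundles
$\mathrm{ev}_i\colon\mathcal B\to\cO_Y$. Let $\K$ be the kernel of $\mathrm{ev}_N$.
The map $g\mapsto g-g(X_N)$ projects $\mathcal B$ onto $\K$. So $\K$ is a bundle of
rank $n$, and it is a direct summand of $\mathcal B$. Consider
$$\sigma=\mathrm{ev}_1+\dots+\mathrm{ev}_n\colon\K\to\cO_Y.$$

Let us find the zero locus of $\sigma$. If all the points $X_i$ coincide, then
$\sigma$ vanishes. If $X_i\neq X_N$ for some $i$, choose $g\in A$ which equals $1$ at
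$X_i$ and vanishes at those $X_j$ which differ from $X_i$. Then $g$ gives an element
of the fiber of $\K$, and $\sigma(g)$ is a positive integer. Hence the zero locus is
$X_1=\dots=X_N$. By Theorem~\ref{haiman}, it has codimension $2N-(N+1)=n$ in the
Cohen--Macaulay scheme $Y$. Therefore the Koszul complex of $\sigma$,
$$0\to\textstyle\bigwedge^n\K\to\dots\to\bigwedge^2\K\to\K\to\cO_Y,$$
is exact except at $\cO_Y$.

Each $\bigwedge^j\K$ is a direct summand of $\mathcal B^{\otimes j}$, so it has no
higher cohomology. Split the Koszul complex into short exact sequences. By
descending induction, the images of its differentials have no higher cohomology
either. Hence the complex of global sections is also exact except at its last term.

It remains to identify this complex. Let $\widehat R=\bC[X_1,\dots,X_N]$. By
Theorem~\ref{haiman}(3), $H^0(Y,\cO_Y)=\widehat R$, and $H^0(Y,\bigwedge^j\K)$ is
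spanned over $\widehat R$ by wedge products of $j$ sections of the form $g-g(X_N)$,
$g\in A$. The map $(\mathrm{ev}_1,\dots,\mathrm{ev}_n)\colon\K\to\cO_Y^n$ is an
isomorphism where the points are distinct. Since $Y$ is integral, all exterior
powers of this map are injective. Denote the standard basis of $\cO_Y^n$ by
$\theta_1,\dots,\theta_n$. Then $H^0(Y,\bigwedge^\bullet\K)$ is identified with the
$\widehat R$-algebra generated by the elements
$$\sum_{i=1}^n\bigl(g(X_i)-g(X_N)\bigr)\theta_i,\qquad g\in A,$$
and the Koszul differential becomes $\delta$.

Put $X_i'=X_i-X_N$ for $i\leq n$. By the Taylor and binomial formulas, these elements
have the same $\widehat R$-span as the elements $\sum_ig(X'_i)\theta_i$, $g\in\mm$.
So the complex of global sections is $(C,\delta)\otimes\bC[X_N]$, where $C$ is
written in the variables $X_1',\dots,X_n'$. This completes the proof.
\end{proof}

\begin{remark}
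We do not know whether $Z_n$ can be taken to be empty. For $\ell\geq3$ we do not know
whether $H_1(C,\delta)$ vanishes, so Problem~\ref{bbt} remains open in that case.
\end{remark}

\section{Some remarks about wreath products and jet differentials}

In this section $\ell=1$. The conjectures of~\cite{BBT} also concern complex
reflection groups. For the wreath product $G(r,1,n)$ of a cyclic group of order $r$
with $S_n$, one keeps only the operators $P_{rk}$. The key lemma covers this case,
because it allows unequal parameters.

\begin{corollary}
If $q\notin B_n$, then $R/\sum_{k\geq1}P_{rk}R$ is isomorphic, as a graded module, to
the coinvariant algebra of $G(r,1,n)$. In particular, its dimension is $r^nn!$.
\end{corollary}

\begin{proof}
We can assume that $q\neq0$. Put $\mu=1/q$. By the proof of Proposition~\ref{conj},
we can replace each $P_{rk}$ by $L_{rk}$. Consider the $R$-subalgebra of $\Omega$
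generated by $\omega_r,\omega_{2r},\dots$. It is the direct sum of the spaces
$x^cC[y]$ over $c\in\{0,\dots,r-1\}^n$, where $C[y]$ is the algebra $C$ in the
variables $y_i=x_i^r$. On such a summand, $d_\mu$ acts as $r\,d_\nu$ with
$\nu_i=(\mu+c_i)/r$. The vector $\nu$ is nonresonant, since $q\notin B_n$.

By Proposition~\ref{acyclic}, this complex has only zeroth homology, which is
$R/\sum_kL_{rk}R$. Let $G(r,1,n)$ act on the $\theta_i$ through its quotient $S_n$.
The free generators $\omega_r,\dots,\omega_{nr}$ are invariant. So the character of
the homology is $\operatorname{ch}R\cdot\prod_{k=1}^n(1-z^{rk})$, which is the
character of the coinvariant algebra~\cite{Che}.
\end{proof}

Now let $V$ be a finite dimensional vector space, and consider formal curves
$\gamma(t)=\sum_{a\geq1}\gamma_at^a$ in $V$. Give the coordinates of $\gamma_a$ the
weight $a$. Let $\mathcal E_m$ be the space of polynomials of weight $m$ in these
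coordinates which are invariant under all substitutions
$t\mapsto t+a_2t^2+a_3t^3+\cdots$. This is the fiber of J.-P.\,Demailly's
bundle~\cite{Dem} of invariant jet differentials of weight $m$ and any order
$k\geq m$. Invariants of small order were computed in~\cite{Rou,Mer}. For invariance
under multiplication by power series, instead of substitution, a link with harmonic
polynomials was found by A.\,Etesse~\cite{Et}. The case $q=1$ of
Theorem~\ref{main1} describes $\mathcal E_m$ for all $m$ and $V$.

\begin{corollary}
As a representation of $GL(V)$,
$$\mathcal E_m\cong\bigoplus_T\mathbb S_{\operatorname{shape}(T)}(V^*),$$
where $\mathbb S_\lambda$ is the Schur functor and $T$ runs over the standard Young
tableaux with $|T|+\operatorname{maj}(T)=m$. In particular, the invariants of degree
$n$ in $\gamma$, of all weights together, form a space of dimension $(\dim V)^n$.
\end{corollary}

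\begin{proof}
A polynomial of degree $n$ and weight $m$ is an $S_n$-invariant linear functional on
$(x_1\cdots x_nR)_m\otimes V^{\otimes n}$. Here we identify $(t\,\bC[t])^{\otimes n}$
with $x_1\cdots x_nR$. The polynomial is invariant under substitutions if and only
if it is killed by the vector fields $t^{k+1}\frac d{dt}$, $k\geq1$. Such a field acts
on $x_1\cdots x_nR$ as $\sum_ix_i^{k+1}\partial_i$. After the shift by
$x_1\cdots x_n$, this is the operator $P_k$ with $q=1$.

Hence the invariants of degree $n$ and weight $m$ form the space
$$\bigl((\Q_1)_{m-n}^*\otimes(V^*)^{\otimes n}\bigr)^{S_n}.$$
By Corollary~\ref{generic}, we can replace $\Q_1$ by $\Q_0$. The statement follows
from Theorem~\ref{classical} and Schur--Weyl duality.
\end{proof}

\begin{example}
For $m=6$ there are four tableaux, and
$$\mathcal E_6\cong\mathbb S_{(6)}(V^*)\oplus\mathbb S_{(4,1)}(V^*)\oplus
\mathbb S_{(3,1)}(V^*)\oplus\mathbb S_{(2,2)}(V^*)\oplus\mathbb S_{(1,1,1)}(V^*)$$
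has one summand for each of them together with the one-row tableau. Their major
indices are $0,1,2,2,3$. The last summand is spanned by the minors of the Wronskian
matrix $(\gamma_1,\gamma_2,\gamma_3)$.
\end{example}

\end{document}
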